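\documentclass{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\dimH}{\dim_{\mathrm H}}

\title{The Exact Overlaps Conjecture over\\ Non-Archimedean Local Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

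\begin{abstract}
We determine the dimension of every self-similar measure generated by finitely many affine maps of a non-archimedean local field, in any characteristic. No separation or algebraicity is assumed, exact overlaps are allowed, and the maps need only contract on average. Over $\Q_p$ the dimension is $\min\{1,h/\chi\}$, where $h$ is the random walk entropy and $\chi$ is the Lyapunov exponent. This proves the $p$-adic form of the exact overlaps conjecture. Over other local fields that formula can fail. We show that subspaces over a closed subfield are the only cause of failure, and we give the corrected formula. The result extends to similarities of $K^d$ with commuting linear parts. The proof studies a Bellman-type inequality for the distance between the measure and its small translates. The slack in this inequality is summable over all scales, so any loss of entropy forces approximate invariance under a nonzero closed subgroup.
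\end{abstract}

\section{Introduction}

Let $K$ be a non-archimedean local field, that is, a finite extension of $\Q_p$ or of $\F_p((t))$. Normalize the absolute value so that multiplication by $\lambda$ scales Haar measure by $|\lambda|$. Then $K$ has Hausdorff dimension one. Fix a finite family of invertible maps $g_i(x)=\lambda_i x+t_i$, $i\in\Lambda$, and positive probabilities $p_i$ with
\[
\chi=-\sum_i p_i\log|\lambda_i|>0 .
\]
Choose indices $\omega_1,\omega_2,\dots$ independently with these probabilities, and put $G_n=g_{\omega_1}\circ\dots\circ g_{\omega_n}$. The points $G_n(0)$ converge almost surely. The law $\nu$ of their limit is the \emph{self-similar measure} of the system, and the basic problem is to compute its dimension.

With $H$ denoting Shannon entropy, let $h=\lim_n H(G_n)/n$. There is a standard upper bound
\begin{equation}\label{eq:naive}
\dim\nu\le\min\{1,\;h/\chi\}.
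\end{equation}
The system has \emph{no exact overlaps} if distinct words give distinct compositions, and then $h=-\sum_i p_i\log p_i$. On the real line, the exact overlaps conjecture asserts equality in \eqref{eq:naive} in this case. Its entropy form asserts equality for all systems. Following the work of Hochman~\cite{hochman2014}, Varj\'u~\cite{varju} and Rapaport~\cite{rapaport2022}, the real conjecture was proved in 2026~\cite{openai,kk}.

The same question over $K$ meets an additional obstacle. A measure on $\mathbb R$ that is nearly invariant under a small translation looks locally uniform at slightly larger scales. This is false in $\F_p((t))$, where each translation has order $p$ and closed subgroups of every dimension between zero and one exist. Equality in \eqref{eq:naive} can in fact fail (Example~\ref{ex:subfield}). A complete answer must therefore identify which subgroups can lower the dimension, and by how much. We give such an answer for all $K$.

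\section{Background}

Hochman~\cite{hochman2014} proved that a dimension drop on the real line forces compositions of length $n$ to be superexponentially close. This settles the conjecture for algebraic parameters, and it also settles Furstenberg's conjecture on projections of the one-dimensional Sierpi\'nski gasket. Varj\'u~\cite{varju} treated Bernoulli convolutions with transcendental parameter. Rapaport~\cite{rapaport2022} treated algebraic ratios with arbitrary translations. Examples of Baker~\cite{baker} and of B\'ar\'any and K\"aenm\"aki~\cite{bk} show that superexponential closeness can occur without exact overlaps, so a general proof cannot rest on separation.

In $\mathbb R^d$, Hochman~\cite{hochman2015} identified a second source of dimension drop: the measure may be saturated along an invariant linear subspace. The shape of our formula comes from this idea. Here, however, the relevant subgroups need not be $K$-linear.

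Random walks on the affine group of a local field were studied by Cartwright, Kaimanovich and Woess~\cite{ckw}, and $p$-adic self-similar measures by Hare and V\'avra~\cite{hv}. Shen~\cite{shen} discusses the role of closed subfields in related projection problems. We are not aware of an earlier dimension formula over $K$ that covers arbitrary overlaps.

The closest results are the real entropy formula of OpenAI~\cite{openai} and of Kittle and Kogler~\cite{kk}, and Rapaport's theorem for real diagonal systems~\cite{rapaport2026}. The principle that unresolved entropy can be collected scale by scale, with no bound on the depth at which it appears, belongs to this line of work, and we claim no novelty for it. Comparing a law with sums of its independent copies is also an established device~\cite{kv,hochman2014}, and our proof of exact dimensionality follows Feng and Hu~\cite{fenghu}. What we add is a recursion that records the direction of a small translation as well as its size, and a passage from one such direction to a saturated closed subgroup. No result about real self-similar measures is used in the proofs.

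\section{The Dimension Formula}

We state the result in $K^d$ with the maximum norm. Let $g_i(x)=A_ix+t_i$, $i\in\Lambda$, be a finite family in which the linear maps $A_i$ commute and satisfy $\|A_ix\|=r_i\|x\|$ with $r_i>0$. Assume that
\[
\chi=-\sum_ip_i\log r_i>0,
\]
and define $G_n$ and $\nu$ as before. For $d=1$ this is exactly the setting of the introduction. Recall that $\nu$ is \emph{exact dimensional} if $\log\nu(B(x,r))/\log r$ tends to a constant $\dim\nu$ as $r\to0$, for $\nu$-almost every $x$.

Let $\calW$ be the family of closed additive subgroups $W\subset K^d$ such that $A_iW=W$ for all $i$. For $W\in\calW$, the map $G_n$ induces a map $G_n^W$ of $K^d/W$. Put
\[
h_W=\lim_{n\to\infty}\frac1nH(G_n^W)=\inf_n\frac1nH(G_n^W).
\]
The limit exists by subadditivity, and $h_{\{0\}}=h$.

\begin{theorem}\label{thm:main}
The measure $\nu$ is exact dimensional, and
\begin{equation}\label{eq:main}
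\dim\nu=\min_{W\in\calW}\Big\{\dimH W+\frac{h_W}{\chi}\Big\}.
\end{equation}
\end{theorem}

Section~\ref{sec:proof} reduces this theorem to four propositions, which are proved in Appendix~\ref{app:proofs}.

\begin{remark}
Each $W$ gives an upper bound on $\dim\nu$. The cosets of $W$ carry at most $\dimH W$, and the projection to $K^d/W$ has dimension at most $h_W/\chi$. The choices $W=\{0\}$ and $W=K^d$ give $h/\chi$ and $d$. The content of the theorem is that one of these bounds is always attained.
\end{remark}

For scalar ratios, $\calW$ can be described explicitly.

\begin{corollary}\label{cor:line}
Let $d=1$, and let $K_0$ be the smallest closed subfield of $K$ containing all the $\lambda_i$. Then $[K:K_0]<\infty$ and
\[
\dim\nu=\min_W\Big\{\frac{\dim_{K_0}W}{[K:K_0]}+\frac{h_W}{\chi}\Big\},
\]
where $W$ ranges over the $K_0$-subspaces of $K$. If $K_0=K$, which always holds for $K=\Q_p$, then
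\[
\dim\nu=\min\{1,\;h/\chi\}.
\]
If, in addition, every $|\lambda_i|<1$ and there are no exact overlaps, then the attractor has Hausdorff dimension $\min\{1,s\}$, where $\sum_i|\lambda_i|^s=1$.
\end{corollary}

The deduction is in Appendix~\ref{app:cor}. The next two examples illustrate the cases $K_0=K$ and $K_0\ne K$.

\begin{example}[Furstenberg's projection problem]
Let $(K,\pi,F)$ be $(\Q_p,p,\Q)$ or $(\F_p((t)),t,\F_p(t))$. For a nonempty set $P\subset\{0,\dots,p-1\}^2$ and $u\in K\setminus F$, consider the maps $x\mapsto\pi x+a+ub$ with $(a,b)\in P$. An exact overlap would give
\[
\sum_n(a_n-a_n')\pi^n+u\sum_n(b_n-b_n')\pi^n=0 .
\]
Both finite sums lie in $F$, so both vanish and the two words coincide. Hence the set
\[
\Big\{\sum_{n\ge0}(a_n+ub_n)\pi^n:(a_n,b_n)\in P\Big\}
\]
has dimension $\min\{1,\log|P|/\log p\}$ for every $u\notin F$.
\end{example}

\begin{example}[A subfield obstruction]\label{ex:subfield}
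Let $K=\F_p((t))$ with $p\ge3$, and let $K_0=\F_p((t^2))$, so that $K=K_0\oplus tK_0$. Choose a set $B\subset K_0$ of $p^2$ elements that are linearly independent over $\F_p(t^2)$. Give equal weights to the maps $x\mapsto t^2x+b+\epsilon t$, with $b\in B$ and $\epsilon\in\{0,1\}$. There are no exact overlaps, so $h/\chi=\log(2p^2)/(2\log p)>1$. However, $h_{K_0}=\log2$, and therefore
\[
\dim\nu\le\frac12+\frac{\log2}{2\log p}<1 .
\]
This happens although $\nu$ is not supported on a coset of any proper $K_0$-subspace.
\end{example}

\subsection{Poisson Boundaries}

The space $(K,\nu)$ is a boundary of the random walk $G_n$. By Proposition~\ref{prop:exact} below, its Furstenberg entropy is $\chi\dim\nu$. Combining Corollary~\ref{cor:line} with the entropy criterion (Fact~\ref{fact:kv}) gives the following test, which includes the critical case $h=\chi$.

\begin{corollary}
If $d=1$ and $K_0=K$, then $(K,\nu)$ is the Poisson boundary of the walk if and only if $h\le\chi$.
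\end{corollary}

\section{From Lost Entropy to Invariant Subgroups}\label{sec:proof}

The proof is an induction on quotients. A quotient $K^d/W$ need not be a vector space over $K$, so we first pass to a setting that is closed under this operation.

\subsection{Filtered Systems}

Let $V$ be an abelian group with subgroups $V_k\supset V_{k+1}$, $k\in\Z$, such that
\[
\bigcup_kV_k=V,\qquad \bigcap_kV_k=\{0\},\qquad Q:=|V_0/V_1|<\infty .
\]
Assume that $V$ is complete in the topology they define. Let $\Gamma$ be an abelian group generated by elements $A_i$, $i\in\Lambda$, acting on $V$ by automorphisms. Assume that there is a surjective homomorphism $e:\Gamma\to\Z$ with
\[
\gamma V_k=V_{k+e(\gamma)}\quad\text{and}\quad \bar e:=\sum_ip_ie(A_i)>0 .
\]
We call these data, together with maps $g_i(x)=A_ix+t_i$, a \emph{filtered system}. Every $V_k/V_{k+1}$ has $Q$ elements, and $V_0$ is compact.

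Write $[x]_k$ for the class of $x$ modulo $V_k$, and $v(x)=\sup\{k:x\in V_k\}$. Put
\[
G_n(x)=L_nx+Y_n,\qquad E_n=e(L_n),\qquad X=\lim_nY_n ,
\]
where $L_n=A_{\omega_1}\cdots A_{\omega_n}\in\Gamma$. The limit exists because $E_n\to\infty$ almost surely, and $\nu$ denotes its law. If $\sigma$ is the shift on sequences $\omega$, then
\begin{equation}\label{eq:selfsim}
X=Y_n+L_n(X\circ\sigma^n).
\end{equation}

For a closed $\Gamma$-invariant subgroup $W$, let $Q_W=|(W\cap V_0)/(W\cap V_1)|$. The images of the $V_k$ make $V/W$ a filtered system, with $Q$ replaced by $Q/Q_W$. Finally, with $I$ denoting mutual information, put
\[
H_k=H([X]_k),\qquad J=I(\omega_1;X),\qquad \alpha=J/\bar e ,
\]
and let $\alpha_W$ be the value of $\alpha$ for $V/W$. Logarithms are natural.

\begin{proposition}\label{prop:exact}
In every filtered system the following hold.
\begin{enumerate}
\item[(i)] $H_k<\infty$ for all $k$. As $k\to\infty$, we have $H_k/k\to\alpha$, and $-k^{-1}\log\nu(X+V_k)\to\alpha$ almost surely.
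\item[(ii)] $I(\omega_1,\dots,\omega_n;X)=nJ$ for all $n$, and $J\le h$.
\item[(iii)] $\alpha\le\log Q_W+\alpha_W$ for every closed invariant subgroup $W$.
\end{enumerate}
\end{proposition}

The proof is in Appendix~\ref{app:exact}.

\subsection{Lost Entropy Causes Prediction Errors}

If $J<h$, then part of the entropy of $Y_n$ lies below its natural scale $n\bar e$. We measure this part by errors in guessing one more digit. For a finitely supported law $\theta$ on $V$ and $Y\sim\theta$, let
\[
s_\ell(\theta)=\min_\psi\PP\big([Y]_{\ell+1}\ne\psi([Y]_\ell)\big).
\]
When $m$ divides $n$, cut $\omega_1,\dots,\omega_n$ into blocks of length $m$. Let $\calA_n$ be the list of the linear parts of these blocks, and let $\theta_n$ be the conditional law of $Y_n$ given $\calA_n$. Note that $\calA_n$ determines $L_n$.

\begin{proposition}\label{prop:errors}
Suppose that $J<h$. There are $c,\eta>0$ and an integer $m$ such that, for all large multiples $n$ of $m$,
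\[
\E\Big[\mathbf 1_{\Omega_n}\sum_{\ell\ge a_n}s_\ell(\theta_n)\Big]\ge cn,
\]
where $a_n=\lceil n(\bar e+2\eta)\rceil$ and $\Omega_n=\{E_n\le n(\bar e+\eta)\}$.
\end{proposition}

The proof is in Appendix~\ref{app:errors}. The sum has no upper limit, and the errors may occur at arbitrarily deep levels.

\subsection{A Bellman Inequality for Translations}

Assume $Q\ge2$ and fix a precision $T\ge1$. The state space is
\[
\calS=\big\{z=(\ell,w):\ \ell\in\Z,\ \ w\in V_\ell/V_{\ell+T},\ \ w\notin V_{\ell+1}/V_{\ell+T}\big\}.
\]
We call $\ell=\ell(z)$ the level of $z$. Each level is finite. The group $\Gamma$ acts by $\gamma(\ell,w)=(\ell+e(\gamma),\gamma w)$. Every orbit meets level zero, so there are finitely many orbits.

For $z=(\ell,w)$, regard a finite measure $\theta$ on $V$ as a function on the countable group $V/V_{\ell+T}$, and define
\[
\|\theta\|_z=\sum_C\Big(\sum_{x\in C}\big(\theta(x)-\theta(x+w)\big)^2\Big)^{1/2},
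\]
where $C$ runs over the cosets of the cyclic group generated by $w$. This is a translation-invariant seminorm. It is at most $2$ on probability measures, and $\|\gamma\theta\|_z=\|\theta\|_{\gamma^{-1}z}$ for the push-forward $\gamma\theta$.

Set $D(z)=\|\nu\|_z$. By \eqref{eq:selfsim} and the triangle inequality,
\begin{equation}\label{eq:bellman}
f(z):=\sum_ip_iD(A_i^{-1}z)-D(z)\ \ge\ 0 .
\end{equation}
Here the level acts as a remaining horizon: applying $g_i$ uses up $e(A_i)$ of it. The slack $f$ measures the smoothing produced by one step.

\begin{proposition}\label{prop:bellman}
We have $\sum_{z\in\calS}f(z)<\infty$. On each $\Gamma$-orbit, $D(z)$ has a limit as $\ell(z)\to\infty$. If $J<h$, then at least one of these limits is zero.
\end{proposition}

The proof is in Appendix~\ref{app:bellman}. Applying this for every $T$ produces a vector whose entire orbit consists of approximate symmetries of $\nu$ at small scales. The closed subgroup generated by that orbit is the one we need.

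\begin{proposition}\label{prop:saturation}
If $J<h$, there is a closed invariant subgroup $W$ with $Q_W\ge2$ and $\alpha=\log Q_W+\alpha_W$.
\end{proposition}

The proof is in Appendix~\ref{app:saturation}.

\subsection{Proof of Theorem~\ref{thm:main}}

We claim that every filtered system satisfies
\begin{equation}\label{eq:abstract}
\alpha=\min_W\big\{\log Q_W+h_W/\bar e\big\},
\end{equation}
where $W$ ranges over the closed invariant subgroups. Every term is at least $\alpha$, by Proposition~\ref{prop:exact}(iii) and by part (ii) applied to $V/W$.

We show by induction on $Q$ that some term equals $\alpha$. If $J=h$, take $W=\{0\}$. This includes the case $Q=1$, where $V=\{0\}$. If $J<h$, take $W$ from Proposition~\ref{prop:saturation}. Since $Q/Q_W<Q$, the induction hypothesis for $V/W$ gives a closed invariant $W'\supset W$ with
\[
\alpha_W=\log(Q_{W'}/Q_W)+h_{W'}/\bar e .
\]
Then $\alpha=\log Q_{W'}+h_{W'}/\bar e$, which proves \eqref{eq:abstract}.

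Now let $V=K^d$. The numbers $r_i$ lie in the discrete value group of $K$, and they are not all $1$. They therefore generate a group $\rho^{\Z}$ with $0<\rho<1$. The balls $V_k=\{\|x\|\le\rho^k\}$ define a filtered system with $r_i=\rho^{e(A_i)}$ and $\chi=\bar e\log(1/\rho)$. By Proposition~\ref{prop:exact}(i), $\nu$ is exact dimensional with $\dim\nu=\alpha/\log(1/\rho)$.

For $W\in\calW$, the Haar measure of a ball of radius $\rho^k$ in $W$ is proportional to $Q_W^{-k}$. Hence $\dimH W=\log Q_W/\log(1/\rho)$. Dividing \eqref{eq:abstract} by $\log(1/\rho)$ gives \eqref{eq:main}. \qed

\section{Conclusion}

On a non-archimedean local field, a self-similar measure loses dimension for only two reasons. Exact overlaps reduce the entropy of the walk, and entropy can be wasted along a saturated subspace over the closed field generated by the ratios. Theorem~\ref{thm:main} accounts for both losses exactly.

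The result is complete for $d=1$. For $d\ge2$ it does not cover noncommuting linear parts. Commutativity is used to condition on linear parts at small entropy cost, and to prove convergence along orbits. Self-affine systems with several Lyapunov exponents are also outside its scope.

\appendix

\section{Additional Background}

Besides the basic identities for entropy and the pointwise ergodic theorem, we use two known results. The second is needed only for the statement about Poisson boundaries.

\begin{fact}[Martingale convergence and Chung's lemma~\cite{chung}]\label{fact:chung}
Let $\xi$ take finitely many values, and let $\sigma$-fields $\mathcal F_k$, $k\ge1$, increase to $\mathcal F_\infty$. On the event $\{\xi=i\}$, put $\varphi_k=-\log\PP(\xi=i\mid\mathcal F_k)$. Then $\varphi_k\to\varphi_\infty$ almost surely, and $\sup_k\varphi_k$ is integrable.
\end{fact}

\begin{fact}[Entropy criterion~\cite{kv}]\label{fact:kv}
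Consider a random walk $G_n$ on a countable group with $H(G_1)<\infty$, and a boundary of the walk with boundary point $X$. This boundary is the Poisson boundary if and only if its Furstenberg entropy $I(G_1;X)$ equals $\lim_nH(G_n)/n$.
\end{fact}

We also need two elementary estimates in a filtered group $V$.

\begin{lemma}\label{lem:size}
For every $V$-valued random variable $Y$ and every $k\in\Z$,
\[
H([Y]_k)\le\big(1+\E(k-v(Y))^+\big)\log(2Q).
\]
\end{lemma}

\begin{proof}
Let $N=(k-v(Y))^+$. Given $N$, the class $[Y]_k$ takes at most $Q^N$ values. Gibbs' inequality with the probabilities $2^{-j-1}$, $j\ge0$, gives $H(N)\le(1+\E N)\log2$. Adding the two bounds proves the claim.
\end{proof}

A digit that is guessed wrongly with a small probability $s$ can have entropy of order $s\log(1/s)$. The next lemma removes the logarithm, at the price of the entropy of a convolution power.

\begin{lemma}\label{lem:copies}
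Let $Y$ have a finitely supported law $\theta$ on $V$. For all integers $a$ and $r\ge1$,
\[
H(Y\mid[Y]_a)\le\frac1rH(\theta^{*r})+(r\log Q+2)\sum_{\ell\ge a}s_\ell(\theta).
\]
\end{lemma}

\begin{proof}
First let $\xi=(\xi_1,\dots,\xi_r)$ have independent coordinates in an abelian group of order $Q$. Put $\Sigma=\sum_j\xi_j$ and $s=\sum_j\PP(\xi_j\ne0)$. We claim that
\begin{equation}\label{eq:onedigit}
\sum_jH(\xi_j)-H(\Sigma)=H(\xi\mid\Sigma)\le(r\log Q+2)s .
\end{equation}
Let $B=\mathbf 1\{\xi\ne0\}$. Then $H(\xi\mid B)\le sr\log Q$.

Next let $b=\PP(B=1,\Sigma=0)$. This event requires two nonzero coordinates, so $b\le s^2$. When $\Sigma\ne0$, the value of $B$ is determined. The binary entropy of $x$ is at most $x+x\log(1/x)$, and so
\[
H(B\mid\Sigma)\le b+b\log(1/b)\le2\sqrt b\le2s .
\]
Since $H(\xi\mid\Sigma)\le H(B\mid\Sigma)+H(\xi\mid B)$, this proves \eqref{eq:onedigit}.

Now let $Y^1,\dots,Y^r$ be independent copies of $Y$, with sum $S$. Fix $\ell$ and condition on all the classes $[Y^j]_\ell$. Let $\xi_j\in V_\ell/V_{\ell+1}$ be $[Y^j]_{\ell+1}$ minus its conditionally most likely value. The $\xi_j$ are conditionally independent, and the corresponding $s$ has mean $rs_\ell(\theta)$. The conditioning determines $[S]_\ell$, so averaging \eqref{eq:onedigit} gives
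\[
rH([Y]_{\ell+1}\mid[Y]_\ell)\le H([S]_{\ell+1}\mid[S]_\ell)+(r\log Q+2)\,r\,s_\ell(\theta).
\]
Sum over $\ell\ge a$. By the chain rule and finiteness of the support, the left sides add up to $rH(Y\mid[Y]_a)$. The entropy terms on the right add up to at most $H(S)$.
\end{proof}

\section{Deferred Proofs}\label{app:proofs}

Throughout, put $e_*=\max_i|e(A_i)|$ and $\tau_k=\min\{n:E_n\ge k\}$ for $k\ge1$. Then $k\le E_{\tau_k}<k+e_*$, and $\tau_k/k\to1/\bar e$ almost surely.

\subsection{Proof of Proposition~\ref{prop:exact}}\label{app:exact}

\paragraph{Part (i).}
Since $X=\sum_{n\ge0}L_nt_{\omega_{n+1}}$, we have $v(X)\ge\min_iv(t_i)+\min_nE_n$. The walk $E_n$ has bounded steps and positive drift, so its minimum is integrable. Therefore
\begin{equation}\label{eq:moment}
\E(-v(X))^+<\infty,
\end{equation}
and Lemma~\ref{lem:size} gives $H_k<\infty$.

Put $\iota_k=-\log\nu(X+V_k)$. Define $\varphi_k$ as in Fact~\ref{fact:chung}, with $\xi=\omega_1$ and with $\mathcal F_k$ generated by $[X]_k$. The identity
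\[
\PP(\omega_1=i,\ X\in x+V_k)=p_i\,\nu\big(g_i^{-1}x+V_{k-e(A_i)}\big)
\]
gives
\begin{equation}\label{eq:cocycle}
\iota_k=-\log p_{\omega_1}-\varphi_k+\iota_{k-E_1}\circ\sigma .
\end{equation}
Taking expectations,
\[
H_k-\sum_ip_iH_{k-e(A_i)}=I(\omega_1;[X]_k)\longrightarrow J .
\]
Because $0\le H_{k+1}-H_k\le\log Q$, the sum of the left side over $1\le k\le N$ is $\bar eH_N+O(1)$. Hence $H_N/N\to\alpha$.

For the almost sure statement, iterate \eqref{eq:cocycle} up to time $\tau=\tau_k$:
\begin{equation}\label{eq:iterated}
\iota_k=\sum_{j<\tau}\big(-\log p_{\omega_{j+1}}-\varphi_{k-E_j}\circ\sigma^j\big)+\iota_{k-E_\tau}\circ\sigma^\tau .
\end{equation}
The last term lies between $0$ and $\iota_0\circ\sigma^\tau$. It is $o(k)$ almost surely, since $\iota_0$ is integrable.

For $M\ge1$, let $\Phi_M=\sup_{l\ge M}|\varphi_l-\varphi_\infty|$. By Fact~\ref{fact:chung}, $\Phi_1$ is integrable and $\E\Phi_M\to0$. For $k>M$,
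\[
\sum_{j<\tau_k}|\varphi_{k-E_j}-\varphi_\infty|\circ\sigma^j
\le\sum_{j<\tau_k}\Phi_M\circ\sigma^j+\sum_{\tau_{k-M}\le j<\tau_k}\Phi_1\circ\sigma^j .
\]
Since $\tau_{k-M}/\tau_k\to1$, the ergodic theorem shows that the right side divided by $\tau_k$ tends to $\E\Phi_M$. Letting $M\to\infty$, we may replace every $\varphi_{k-E_j}$ in \eqref{eq:iterated} by $\varphi_\infty$, with total error $o(k)$. The ergodic theorem now gives
\[
\iota_k/\tau_k\longrightarrow H(\omega_1)-H(\omega_1\mid X)=J,
\]
and so $\iota_k/k\to\alpha$.

\paragraph{Part (ii).}
Given $\omega_1,\dots,\omega_{j-1}$, the point $X$ is a bijective image of $X\circ\sigma^{j-1}$. Thus $I(\omega_j;X\mid\omega_1,\dots,\omega_{j-1})=J$, and the chain rule gives the first assertion. By \eqref{eq:selfsim}, $X$ depends on the first $n$ symbols only through $G_n$. Hence $nJ\le H(G_n)$ for all $n$, and $J\le h$.

\paragraph{Part (iii).}
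Let $k\ge0$. Given $[X]_0$ and $X$ modulo $W+V_k$, the class $[X]_k$ lies in a known coset of $((W\cap V_0)+V_k)/V_k$. This group has $Q_W^k$ elements, so
\[
H_k\le H_0+H\big(X\bmod(W+V_k)\big)+k\log Q_W .
\]
Divide by $k$ and apply part (i) to $V$ and to $V/W$. \qed

\subsection{Proof of Proposition~\ref{prop:errors}}\label{app:errors}

Let $\delta=(h-J)/4$. Choose $m$, then $r$, and then $\eta$ so that
\[
|\Lambda|\log(m+1)\le\delta m,\qquad |\Lambda|^m\log(r+1)\le\delta rm,\qquad 2\eta\log(2Q)=\delta .
\]

Since $\Gamma$ is abelian, $L_m$ takes at most $(m+1)^{|\Lambda|}$ values. Thus $H(\calA_n)\le\delta n$. As $\calA_n$ determines $L_n$,
\[
H(Y_n\mid\calA_n)=H(G_n\mid\calA_n)\ge H(G_n)-H(\calA_n)\ge nh-\delta n .
\]

Let $X'=X\circ\sigma^n$, so that $Y_n=X-L_nX'$ and $v(L_nX')=E_n+v(X')$. By Proposition~\ref{prop:exact}(ii) and Lemma~\ref{lem:size},
\begin{align*}
H([Y_n]_{a_n})&=I([Y_n]_{a_n};X)+H([Y_n]_{a_n}\mid X)\\
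&\le nJ+H([L_nX']_{a_n})\\
&\le nJ+\big(1+\E(a_n-E_n-v(X'))^+\big)\log(2Q)\ \le\ nJ+\delta n+o(n).
\end{align*}
The last step uses \eqref{eq:moment} and $\E|E_n-n\bar e|=o(n)$. Subtracting the two estimates gives
\begin{equation}\label{eq:hidden}
H\big(Y_n\mid\calA_n,[Y_n]_{a_n}\big)\ge2\delta n-o(n).
\end{equation}
The event $\Omega_n$ is determined by $\calA_n$ and has probability tending to one. Also $Y_n$ takes at most $|\Lambda|^n$ values. Hence the complement of $\Omega_n$ contributes only $o(n)$ to \eqref{eq:hidden}.

For a word $u\in\Lambda^m$, let $t_u$ be the translation part of the corresponding composition. If $u_0,u_1,\dots$ are the successive blocks of $\omega$, then
\[
Y_n=\sum_{j<n/m}L_{jm}t_{u_j},
\]
and every $L_{jm}$ is fixed by $\calA_n$. A sum of $r$ samples from $\theta_n$ is therefore determined by how many times each word occurs in each of the $n/m$ positions. It follows that
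\[
\frac1rH(\theta_n^{*r})\le\frac{n|\Lambda|^m\log(r+1)}{rm}\le\delta n .
\]

Apply Lemma~\ref{lem:copies} to $\theta_n$ and average over $\Omega_n$. Together with \eqref{eq:hidden}, this gives
\[
(r\log Q+2)\,\E\Big[\mathbf 1_{\Omega_n}\sum_{\ell\ge a_n}s_\ell(\theta_n)\Big]\ge\delta n-o(n).
\]
We may take $c=\delta/(2r\log Q+4)$. \qed

\subsection{Proof of Proposition~\ref{prop:bellman}}\label{app:bellman}

\paragraph{The slack is summable.}
Fix an orbit $\calO$. Each of its levels has the same finite size $N$. For a bounded function $F$ on $\calO$, let $\widetilde F(\ell)$ be the sum of $F$ over level $\ell$. Since $A_i^{-1}$ maps level $\ell$ bijectively onto level $\ell-e(A_i)$,
\begin{equation}\label{eq:telescope}
\sum_{\substack{z\in\calO\\R'\le\ell(z)\le R}}\Big(\sum_ip_iF(A_i^{-1}z)-F(z)\Big)
=\sum_ip_i\sum_{\ell=R'}^R\big(\widetilde F(\ell-e(A_i))-\widetilde F(\ell)\big).
\end{equation}
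The right side telescopes, so its absolute value is at most $2e_*N\sup|F|$. Take $F=D$. Since $f\ge0$ and there are finitely many orbits, we obtain $\sum_zf(z)<\infty$.

\paragraph{Limits along orbits.}
Take $F=D^2$ in \eqref{eq:telescope}, and use the identity
\[
\sum_ip_iD(A_i^{-1}z)^2-D(z)^2=\sum_ip_i\big(D(A_i^{-1}z)-D(z)\big)^2+2D(z)f(z).
\]
All terms on the right are nonnegative, so they are summable over $\calO$. Hence $D(A_i^{-1}z)-D(z)\to0$ as $\ell(z)\to\infty$. Consequently $D(\gamma z)-D(z)\to0$ for each fixed $\gamma\in\Gamma$.

Choose $z_0\in\calO$ of level zero and $\gamma_0\in\Gamma$ with $e(\gamma_0)=1$. Write level zero of $\calO$ as $\{\gamma_1z_0,\dots,\gamma_Nz_0\}$. By commutativity, level $\ell$ consists of the points $\gamma_j\gamma_0^\ell z_0$. Put $d_\ell=D(\gamma_0^\ell z_0)$. At high levels we then have
\[
D(z)=d_{\ell(z)}+o(1)\quad\text{on }\calO,\qquad d_{\ell+1}-d_\ell=o(1).
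\]
Equation \eqref{eq:telescope} with $F=D$ and $R'=1$ becomes
\[
\sum_{z\in\calO,\ 1\le\ell(z)\le R}f(z)=\text{constant}-\bar eNd_R+o(1).
\]
The left side converges and $\bar e>0$. Thus $d_R$ converges, and so does $D$ along $\calO$.

\paragraph{Prediction errors create slack.}
Let $z=(\ell,w)$, and let $M$ be the order of $w$, so that $2\le M\le Q^T$. On each coset of $\langle w\rangle$, the function $x\mapsto\mu(x)-\mu(x+w)$ has mean zero for any measure $\mu$. On mean-zero functions on a cycle of length $M$, averaging with the shift has $\ell^2$ operator norm
\[
\max_{0<j<M}|\cos(\pi j/M)|=\cos(\pi/M).
\]
With $\kappa=1-\cos(\pi/Q^T)>0$, it follows that
\begin{equation}\label{eq:contract}
\big\|\tfrac12(\delta_0+\delta_w)*\mu\big\|_z\le(1-\kappa)\|\mu\|_z .
\end{equation}

For a finitely supported probability law $\theta$, viewed on $V/V_{\ell+T}$, define
\[
\beta(x)=\min\{\theta(x),\theta(x+w)\},\qquad b_z(\theta)=\sum_x\beta(x).
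\]
Since $\beta(x)+\beta(x-w)\le2\theta(x)$, the measure $\theta-\beta*\frac12(\delta_0+\delta_w)$ is nonnegative. Its mass is $1-b_z(\theta)$. By translation invariance of the seminorm and \eqref{eq:contract},
\begin{equation}\label{eq:gain}
\|\theta*\mu\|_z\le\big(1-\kappa b_z(\theta)\big)\|\mu\|_z .
\end{equation}

We also have
\begin{equation}\label{eq:pairs}
\sum_{\ell(z)=\ell}b_z(\theta)\ge s_\ell(\theta).
\end{equation}
Indeed, the left side is the sum of $\min\{\theta(x),\theta(y)\}$ over ordered pairs in $V/V_{\ell+T}$ that agree modulo $V_\ell$ but not modulo $V_{\ell+1}$. In each $V_\ell$-coset, fix a heaviest point $x$ and keep only the pairs beginning with $x$. The remaining sum is the error probability of guessing $[x]_{\ell+1}$ in that coset. This is at least $s_\ell(\theta)$.

\paragraph{One limit vanishes.}
Suppose that $J<h$ and that all the orbit limits are positive. Then there is $c_0>0$ with $D(z)\ge c_0$ at all sufficiently high levels. Take $m,\eta,c$ from Proposition~\ref{prop:errors}, and let $n$ be a large multiple of $m$.

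Given $\calA_n$, the law of $X$ is $\theta_n*(L_n\nu)$. The triangle inequality and \eqref{eq:gain} give the inequality in
\begin{equation}\label{eq:nstep}
\kappa\,\E\big[b_z(\theta_n)D(L_n^{-1}z)\big]\le\E D(L_n^{-1}z)-D(z)=\sum_{j<n}\E f(L_j^{-1}z).
\end{equation}
The equality follows by iterating \eqref{eq:bellman}.

Sum \eqref{eq:nstep} over all $z$ with $\ell(z)\ge a_n$. On $\Omega_n$, the state $L_n^{-1}z$ has level at least $\eta n$, so $D(L_n^{-1}z)\ge c_0$. By \eqref{eq:pairs} and Proposition~\ref{prop:errors}, the left sides add up to at least $\kappa c_0cn$.

Put $\varepsilon(R)=\sum_{\ell(z)\ge R}f(z)$. This function is bounded, nonincreasing, and tends to zero as $R\to\infty$. The right sides add up to
\[
\sum_{j<n}\E\,\varepsilon(a_n-E_j)\le n\,\E\,\varepsilon\Big(a_n-\max_{j\le n}E_j\Big).
\]
Since $n^{-1}\max_{j\le n}E_j\to\bar e$ almost surely, this is $o(n)$ by dominated convergence. We have reached a contradiction. \qed

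\subsection{Proof of Proposition~\ref{prop:saturation}}\label{app:saturation}

\paragraph{One direction for all precisions.}
For $w\in V\setminus\{0\}$ and $T\ge1$, put
\[
\Delta_T(w)=\sum_{x\in V/V_{v(w)+T}}|\nu(x)-\nu(x+w)| .
\]
Then $\Delta_T\le\Delta_{T+1}$. If $z$ is the state of precision $T$ determined by $w$, the Cauchy--Schwarz inequality gives $\Delta_T(w)\le Q^{T/2}D(z)$. Let
\[
B_T=\Big\{w\in V_0\setminus V_1:\ \lim_{k\to\infty}\ \sup_{e(\gamma)\ge k}\Delta_T(\gamma w)=0\Big\}.
\]
Proposition~\ref{prop:bellman} shows that $B_T$ is nonempty. It is a finite union of cosets of $V_T$, hence compact, and $B_{T+1}\subset B_T$. We may therefore fix $w\in\bigcap_TB_T$.

\paragraph{The subgroup.}
Let $U_k\subset V_k$ be the subgroup generated by $\{\gamma w:e(\gamma)\ge k\}$, so that $\gamma U_k=U_{k+e(\gamma)}$. Let $W$ be the closure of $\bigcup_kU_k$. It is a closed invariant subgroup, and $Q_W\ge2$ because $w\in W$.

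For $j\ge0$, let $M_j$ be the image of $U_{-j}\cap V_0$ in $V_0/V_1$. These finite groups increase with $j$. By density, their union is the image of $W\cap V_0$. Thus there is $j_0$ such that $|M_j|=Q_W$ for all $j\ge j_0$.

Fix $T\ge j_0+1$, and let $F_k$ be the image of $U_k$ in $V_k/V_{k+T}$. Applying an element of $\Gamma$ with $e=k+j$ shows that the image of $U_k\cap V_{k+j}$ in $V_{k+j}/V_{k+j+1}$ has $|M_j|$ elements. Hence, for every $k$,
\begin{equation}\label{eq:sizeF}
|F_k|=\prod_{j=0}^{T-1}|M_j|\ge Q_W^{T-j_0}.
\end{equation}

\paragraph{Entropy along the subgroup.}
Each element of $F_k$ is a sum of at most $Q^T$ classes $\gamma w$ with $e(\gamma)\ge k$. Translation by one such class changes the law of $[X]_{k+T}$ by at most $\Delta_T(\gamma w)$ in $\ell^1$. As $k\to\infty$, this law is therefore within $o(1)$ in $\ell^1$ of its average over translations by $F_k$.

Let $Z_k$ be $X$ modulo $U_k+V_{k+T}$. The distance just bounded is the expected $\ell^1$ distance between the conditional law of $[X]_{k+T}$ given $Z_k$ and the uniform law on the corresponding $F_k$-coset. Entropy is continuous on a fixed finite simplex, so
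\begin{equation}\label{eq:fibre}
H([X]_{k+T}\mid Z_k)=\log|F_k|-o(1).
\end{equation}

\paragraph{Entropy across the subgroup.}
Write $\overline H_k=H(X\bmod(W+V_k))$. Let $\tau=\tau_k$ and $X'=X\circ\sigma^\tau$. Then $X'$ has law $\nu$ and is independent of the word $\omega_1\dots\omega_\tau$.

Condition on this word, and recall that $k\le E_\tau<k+e_*$. By \eqref{eq:selfsim}, the class $[X']_0$ then determines $[X]_k$. Also $Z_k$ determines $X$ modulo $W+V_{k+T}$, and hence $X'$ modulo $W+V_{T-e_*}$. Since conditioning reduces entropy,
\begin{equation}\label{eq:base}
H(Z_k\mid[X]_k)\ge H\big(X'\bmod(W+V_{T-e_*})\ \big|\ [X']_0\big)\ge\overline H_{T-e_*}-H_0 .
\end{equation}

Because $V_{k+T}\subset U_k+V_{k+T}\subset V_k$, the chain rule gives
\[
H_{k+T}-H_k=H(Z_k\mid[X]_k)+H([X]_{k+T}\mid Z_k).
\]
Insert \eqref{eq:sizeF}, \eqref{eq:fibre} and \eqref{eq:base}, and average over $k$. Proposition~\ref{prop:exact}(i) yields
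\[
T\alpha\ge(T-j_0)\log Q_W+\overline H_{T-e_*}-H_0 .
\]
Divide by $T$ and let $T\to\infty$ to get $\alpha\ge\log Q_W+\alpha_W$. The reverse inequality is Proposition~\ref{prop:exact}(iii). \qed

\subsection{Proof of Corollary~\ref{cor:line}}\label{app:cor}

Since $\chi>0$, one of the ratios, say $\lambda$, has $|\lambda|<1$. Let $K_1=\F_p((\lambda))$ in characteristic $p$, and $K_1=\Q_p(\lambda)$ in characteristic zero. In both cases $K_1\subset K_0$ and $[K:K_1]<\infty$.

Let $W\in\calW$. The set $R=\{a\in K:aW\subset W\}$ is a closed subring containing every $\lambda_i^{\pm1}$. In characteristic $p$, it follows at once that $R\supset K_1$. In characteristic zero, $R$ contains $\Z_p[\lambda]$, which is open in $K_1$. Multiplying by powers of $\lambda^{-1}$ again gives $R\supset K_1$.

Thus $R$ is an integral domain of finite dimension over $K_1$, and hence a field. It therefore contains $K_0$, so $W$ is a $K_0$-subspace. Conversely, every $K_0$-subspace is closed and invariant. Multiplication by $\lambda$ scales the Haar measure of such a subspace by $|\lambda|^{\dim_{K_0}W/[K:K_0]}$, so
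\[
\dimH W=\frac{\dim_{K_0}W}{[K:K_0]} .
\]
Theorem~\ref{thm:main} now gives the first formula. If $K_0=K$, the only subspaces are $\{0\}$ and $K$, which gives the second.

For the attractor, choose $p_i=|\lambda_i|^s$. Without exact overlaps we have $h=s\chi$, so the attractor supports a measure of dimension $\min\{1,s\}$. Covering the attractor by the images of a fixed ball under all words of length $n$ shows that its dimension is at most $s$. It is also at most $\dimH K=1$. \qed

\end{document}
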